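\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cS{\mathcal S}
\def\a{\alpha}
\def\e{\varepsilon}
\def\l{\lambda}
\def\s{\sigma}
\def\D{\Delta}
\def\G{\Gamma}
\def\ov{\overline}
\DeclareMathOperator{\mt}{mt}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\im}{Im}

\title{Christoffel functions and universality\\ for arbitrary measures on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The local behavior of the Christoffel--Darboux kernel is determined for compactly supported measures on the complex plane, without a regularity assumption. Sine kernel universality can hold only at points where the measure is flat and the Christoffel function tends to zero, and it does hold at almost every such point. This covers every measure on every rectifiable curve or arc, and it extends to the plane theorems of Eichinger, Luki\'c, Simanek and Woracek for the real line. Pointwise results are proved for power type singularities, jumps and endpoints. They give a form of the Danka--Totik asymptotics that is valid outside the {\bf Reg} class. The proofs use Cauchy transforms of representing measures, Tolsa's theorem on analytic capacity, and Krein's theorem on entire functions.
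\end{abstract}

\tableofcontents

\section{Introduction}

Reproducing kernels of polynomial spaces link orthogonal polynomials with approximation theory, spectral theory and random point processes. Their local theory on the real line has recently been freed from global assumptions. The purpose of this paper is to do the same on the complex plane.

Let $\mu$ be a finite positive Borel measure on $\C$ with compact, infinite support, and let $p_k$ be its orthonormal polynomials. The Christoffel--Darboux kernel and the Christoffel function are
\[
K_n(z,w)=\sum_{k=0}^np_k(z)\ov{p_k(w)},\qquad
\l_n(\mu,z_0)=\frac1{K_n(z_0,z_0)}=\min_{\substack{\deg P\le n\\ P(z_0)=1}}\int|P|^2d\mu .
\]
At a point $z_0$ of the support one asks how large $\l_n(\mu,z_0)$ is, and what $K_n$ looks like near $z_0$.

The first question was studied by M\'at\'e, Nevai and Totik \cite{MNT} on the circle, and by Totik \cite{T10,T14} on curves and arcs. Danka and Totik \cite{DT} treated power type weights under the following assumptions.
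\begin{description}
\item[(DT)] The support $\G$ consists of finitely many continua, and $\mu$ is in the {\bf Reg} class of \cite{ST}, that is, $\|P\|_\G\le e^{o(n)}\|P\|_{L^2(\mu)}$ for $\deg P\le n$. The point $z_0$ lies on the outer boundary of $\G$, the boundary of the unbounded component $\Omega$ of $\C\setminus\G$. Near $z_0$ the set $\G$ is a $C^2$ arc with $z_0$ as an inner point, and $d\mu=w(z)|z-z_0|^\a ds$ there. Here $s$ is arc length, $\a>-1$, and $w$ is positive and continuous.
\end{description}
With $\omega_\G$ denoting the equilibrium density, they proved
\begin{equation}\label{dt}
\l_n(\mu,z_0)\sim\frac{w(z_0)L_\a}{(\pi n\,\omega_\G(z_0))^{\a+1}},\qquad
L_\a=2^{\a+1}\G\Big(\frac{\a+1}2\Big)\G\Big(\frac{\a+3}2\Big),
\end{equation}
and a similar formula at endpoints. Throughout, $\sim$ means that the ratio tends to 1.

The second question is that of universality. For regular measures on the line it was answered, under local assumptions, by Lubinsky \cite{L09}, Totik \cite{T09} and others; see \cite{D17} for power type weights. Eichinger, Luki\'c and Simanek \cite{ELS} then showed that regularity is not needed: for every measure on the line or the circle, the sine kernel appears almost everywhere on the absolutely continuous part. Eichinger, Luki\'c and Woracek \cite{ELW} characterized the regularly varying scaling limits on the line in terms of tangent measures.

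These two papers rest on canonical systems and chains of de Branges spaces, which are not available for a general measure on the plane. The results we know on curves concern the circle and its arcs \cite{LL07,LN,Sim}, and regular measures on a smooth closed contour \cite{LL16}. We shall see that universality is nevertheless a local property on the whole plane.

We need some definitions. For $\a>-1$ and $c_+,c_->0$ let $\s$ be the measure on $\R$ given by
\begin{equation}\label{sigma}
d\s(x)=c_\pm|x|^\a dx,\qquad \pm x>0 .
\end{equation}
Let $\cK_\s$ be the reproducing kernel of the space of entire functions of exponential type at most 1 that lie in $L^2(\s)$, and set $L_\s=1/\cK_\s(0,0)$. For $c_\pm=1$ we have $L_\s=L_\a$ and, with $\cJ_\nu(z)=z^{-\nu}J_\nu(z)$,
\begin{equation}\label{bessel}
\cK_\s(u,v)=\frac{u\,\cJ_{\frac{\a+1}2}(u)\cJ_{\frac{\a-1}2}(\bar v)-\bar v\,\cJ_{\frac{\a+1}2}(\bar v)\cJ_{\frac{\a-1}2}(u)}{2(u-\bar v)},
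\end{equation}
see \cite[Section 50]{dB} and \cite{HV}. For $\s=dx$ we get $L_\s\cK_\s(u,v)=\sin(u-\bar v)/(u-\bar v)$.

Write $\D_r(z)$ for the open disk about $z$ of radius $r$, and $\D_r=\D_r(0)$. For $z_0$ in the support and $|\tau|=1$ put
\[
m(r)=\frac{\mu(\D_r(z_0))}{\s(\D_1)},\qquad \mu_r(E)=\frac{\mu(z_0+\tau rE)}{m(r)} .
\]
We call $\s$ the \emph{tangent} of $\mu$ at $z_0$ (in the direction $\tau$) if $\mu_r\to\s$ vaguely on $\C$ as $r\to0$. If $dx$ is the tangent in some direction, then $\mu$ is \emph{flat} at $z_0$.

We say that \emph{$\s$-universality} holds at $z_0$ (in the direction $\tau$) if there are positive $r_n\to0$ and bounded real $\theta_n$ such that
\begin{equation}\label{univ}
\frac{K_n(z_0+\tau r_nu,\,z_0+\tau r_nv)}{K_n(z_0,z_0)}-e^{i\theta_n(u-\bar v)}L_\s\cK_\s(u,v)\to0
\end{equation}
locally uniformly in $u,v\in\C$. For $\s=dx$ this is \emph{bulk universality}. The exponential factor is present already on the unit circle. For real arguments it cancels from the determinants that give the correlation functions of the Coulomb gas $\prod_{k<l}|z_k-z_l|^2\prod_k d\mu(z_k)$.

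The main theorem locates the points of bulk universality for every measure, up to a null set.

\begin{thm}\label{th1}
Let $\mu$ be any measure with compact, infinite support in $\C$. If bulk universality holds at $z_0$, then $\mu$ is flat at $z_0$ and $\l_n(\mu,z_0)\to0$. Conversely, bulk universality holds at $\mu$-almost every point with these two properties. It holds at $\mu$-almost every flat point of the outer boundary of the support.

In particular, let $\G$ be any rectifiable curve or arc, and let $w$ be the density of the absolutely continuous part of $\mu$ with respect to arc length on $\G$. Then bulk universality holds, with
\[
r_n=\frac{\l_n(\mu,z_0)}{\pi w(z_0)},
\]
at almost every $z_0\in\G$ where $w(z_0)>0$ and $\l_n(\mu,z_0)\to0$.
\end{thm}

The measure need not be supported on $\G$, and its remaining part may be spread over a whole neighborhood of $\G$. If $\mu$ is supported on a Jordan curve or arc, then every point of the support is on the outer boundary, so the condition $\l_n\to0$ can be omitted.

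The second theorem concerns a prescribed point. We say that $\mu$ is \emph{concentrated on a graph} at $z_0$ if there is a Lipschitz function $\varphi:\R\to\R$ such that $\Lambda=\{z_0+\tau(x+i\varphi(x)):x\in\R\}$ satisfies
\begin{equation}\label{graph}
\mu(\D_r(z_0)\setminus\Lambda)=o\big(\mu(\D_r(z_0))\big),\qquad r\to0 .
\end{equation}

\begin{thm}\label{th2}
Let $\s$ be as in \eqref{sigma}.

{\rm(a)} Assume that at $z_0$ the measure $\mu$ has tangent $\s$ and is concentrated on a graph. Then either $\sup_nK_n(z,z)$ is bounded in a neighborhood of $z_0$, or $\l_n(\mu,z_0)\to0$. In the second case \eqref{univ} holds, with $|\theta_n|\le1$, for every sequence $r_n$ such that
\begin{equation}\label{scale}
\l_n(\mu,z_0)\sim L_\s\,m(r_n).
\end{equation}
On the outer boundary of the support the second case occurs.

{\rm(b)} For an arbitrary $\mu$, if \eqref{univ} holds, then $\s$ is the tangent of $\mu$ at $z_0$ and \eqref{scale} holds.
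\end{thm}

Condition \eqref{graph} is automatic on the line, where part (a) is known from \cite{ELW}. On the plane it cannot be dropped; see the example in Section~\ref{secex}. The same example shows that the exceptional set in Theorem~\ref{th1} may be nonempty.

At endpoints the limit is the hard edge Bessel kernel.

\begin{thm}\label{th3}
Assume that at $z_0$ the measure $\mu$ is concentrated on a graph and has as its tangent the measure $x^\a dx$ on $(0,\infty)$, $\a>-1$. Assume also that $\l_n(\mu,z_0)\to0$, which is automatic on the outer boundary. If $\l_n(\mu,z_0)\sim L_{2\a+1}m(r_n)$, then, locally uniformly,
\[
m(r_n)K_n(z_0+\tau r_nu,z_0+\tau r_nv)\to
\frac{u\,\cJ_{\a+1}(\sqrt u)\cJ_\a(\sqrt{\bar v})-\bar v\,\cJ_{\a+1}(\sqrt{\bar v})\cJ_\a(\sqrt u)}{2(u-\bar v)} .
\]
\end{thm}

The dependence of $r_n$ on $n$ is a global matter, and no local hypothesis can determine it. However, it does not change when a power type singularity is inserted. This gives the form that the theorems of \cite{DT} take without regularity.

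\begin{thm}\label{th4}
Assume that $\mu$ is concentrated on a graph at $z_0$ and that $\l_n=\l_n(\mu,z_0)\to0$. Let $\a>-1$, $w_0>0$ and $d\mu^*=|z-z_0|^\a d\mu$. If $\mu$ is flat at $z_0$ and $m(r)\sim w_0r$, then
\[
\l_n(\mu^*,z_0)\sim w_0L_\a\Big(\frac{\l_n}{\pi w_0}\Big)^{\a+1}.
\]
If instead the tangent is $dx$ on $(0,\infty)$ and $m(r)\sim w_0r$, then
\[
\l_n(\mu^*,z_0)\sim w_0\,\G(\a+1)\G(\a+2)\Big(\frac{\l_n}{w_0}\Big)^{\a+1}.
\]
\end{thm}

When $\l_n\sim w_0/(n\omega_\G(z_0))$, the first formula is \eqref{dt}. In the regular case the phase is explicit as well. Let $g_\Omega$ be the Green's function of $\Omega$ with pole at infinity, extended by zero.

\begin{cor}\label{cor}
Assume {\rm(DT)}, let $\tau$ be a unit tangent to $\G$ at $z_0$, and let $A_\pm$ be the derivatives of $g_\Omega$ at $z_0$ in the directions $\pm i\tau$. Then \eqref{univ} holds with the kernel \eqref{bessel} and with
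\[
r_n=\frac1{\pi n\,\omega_\G(z_0)},\qquad \theta_n=\frac{A_--A_+}{A_++A_-}.
\]
\end{cor}

The plan of the proof is as follows. The reproducing property expresses every polynomial of degree at most $n$ as a quotient of two Cauchy integrals, and the denominator does not depend on the polynomial. After rescaling, the limit of this denominator does not vanish identically on either side of the tangent line. If a normalized polynomial were large near $z_0$, then it would be large on a long path, and the denominator would be small on most of that path. In Section~\ref{secbound} we exclude this, so the rescaled kernels form a normal family. In Section~\ref{seclimit} the same quotient shows that the limit functions are of exponential type, and the two decay rates of the denominator identify the limit space. The theorems are deduced in the remaining sections.

Several ideas are borrowed. Cauchy transforms of representing measures are a classical tool for bounded point evaluations, see \cite{Th}, and Tolsa's theorem was brought into that subject in \cite{Br,ARS}. The use of normal families and Paley--Wiener spaces for universality is due to Lubinsky \cite{L08}. The argument with mean types is in the spirit of de Branges' ordering theorem \cite{dB}. The reduction of endpoints to inner points is taken from \cite{DT}.

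\section{Tools}

The letter $C$ denotes constants that may change from line to line. We write $\|\nu\|$ for the total variation of a complex measure and $|E|$ for length. The content $\cont(E)$ is the infimum of $\sum\operatorname{diam}E_k$ over all countable covers $\{E_k\}$ of $E$.

\subsection{Cauchy transforms}

For a finite complex measure $\nu$ let
\[
\cC\nu(a)=\int\frac{d\nu(z)}{z-a},\qquad
\cC_*\nu(a)=\sup_{\e>0}\Big|\int_{|z-a|>\e}\frac{d\nu(z)}{z-a}\Big| .
\]
The first integral converges absolutely for area almost every $a$, and then $|\cC\nu(a)|\le\cC_*\nu(a)$. If $\nu_j\to\nu$ vaguely and $\|\nu_j\|$ is bounded, then $\cC\nu_j$ is bounded in $L^1_{\rm loc}(\C)$ and tends to $\cC\nu$ as a distribution. This follows from Fubini's theorem, because the Cauchy transform of a test function is continuous and vanishes at infinity.

We quote two weak type estimates. In both, $\nu$ is an arbitrary finite complex measure on $\C$ and $t>0$.

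\begin{prop}\label{weakgraph}
If $\Lambda$ is a Lipschitz graph, then $|\{a\in\Lambda:\cC_*\nu(a)>t\}|\le C\|\nu\|/t$, where $C$ depends only on the Lipschitz constant.
\end{prop}

See \cite{MM} or \cite[Chapters 2 and 3]{Tolsa}.

\begin{prop}\label{tolsa}
There is an absolute constant $C_0$ such that every continuum of diameter at least 1 carries a probability measure $\eta$ for which
\[
\eta(E)\le C_0\cont(E),\qquad \eta(\{\cC_*\nu>t\})\le C_0\|\nu\|/t
\]
for all Borel sets $E$ and all $\nu$, $t$.
\end{prop}

Indeed, such a continuum has analytic capacity at least $1/4$. By Tolsa's theorem \cite{Tolsa03} it carries a positive measure with linear growth and with mass bounded from below, on whose $L^2$ space the Cauchy transform is bounded, all with absolute constants. The weak type estimate follows from the $L^2$ bound. See \cite[Chapters 2, 4 and 6]{Tolsa}.

\subsection{Small values of analytic functions}

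The first lemma is a classical estimate of Cartan--Hayman type.

\begin{lem}\label{hayman}
If $v\ge0$ is superharmonic in $\D_1$, then $\cont(\{v>t\})\le Cv(0)/t$.
\end{lem}

\begin{proof}
The function $v$ is the Poisson integral of a measure $\rho_0$ plus the Green potential of a measure $\rho_1$. The measure $d\rho=d\rho_0+(1-|\xi|)d\rho_1$ has mass at most $v(0)$, and $v(\zeta)=\int k(\zeta,\xi)d\rho(\xi)$. With $d=1-|\zeta|$ and $s=|\zeta-\xi|$, the kernel satisfies $k\le 2d/s^2$, and also $k\le(2/d)\log(3d/s)$ when $s<d/2$. Hence $v(\zeta)\le C\beta$ if $\rho(\D_s(\zeta))\le\beta s$ for all $s>0$. By the Vitali covering lemma, the points where this condition fails form a set of content at most $C\|\rho\|/\beta$.
\end{proof}

\begin{lem}\label{small}
Let $D$ be a Jordan domain that contains $\D_{1/B}(z_*)$, and whose boundary has length and chord-arc constant at most $B$. Let $\Phi$ be analytic on $\ov D$, with $|\Phi(z_*)|\ge1/B$ and
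\[
|\{z\in\partial D:|\Phi(z)|>t\}|\le B/t,\qquad t>0 .
\]
Then for every $\delta>0$ there is an $\e>0$, depending only on $\delta$ and $B$, such that $\cont(\{z\in D:|\Phi(z)|<\e\})\le\delta$.
\end{lem}

\begin{proof}
Let $\psi$ map $\D_1$ conformally onto $D$, with $\psi(0)=z_*$. By Lavrentiev's theorem \cite{JK}, \cite[Chapter VII]{GM} there are $p>1$, $\kappa>0$ and $C$, depending only on $B$, such that $\|\psi'\|_{H^p}\le C$ and every $E\subset\partial D$ has harmonic measure at most $C|E|^\kappa$ at $z_*$. So the Poisson integral $h$ of $\log^+|\Phi\circ\psi|$ has $h(0)\le C$. Lemma~\ref{hayman}, applied to $h-\log|\Phi\circ\psi|$, shows that $E_\e=\{|\Phi\circ\psi|<\e\}$ has content at most $C/\log(1/\e)$.

It remains to estimate $\psi(E_\e)$. For $|\xi|=1$ let $S(\xi)$ be the interior of the convex hull of $\xi$ and $\D_{1/2}$, and let $\psi^*(\xi)=\sup_{S(\xi)}|\psi'|$. Then $\|\psi^*\|_p\le C$. For large $t$ the open set $O=\{\psi^*>t\}$ consists of short arcs. The domain $W=\bigcup_{\xi\notin O}S(\xi)$ is starlike with respect to every point of $\D_{1/2}$, and $|\psi'|\le t$ in it. Hence $\psi$ is $Ct$-Lipschitz on $\ov W$.

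The rest of the disk consists of triangles, one over each arc $J$ of $O$. The other two sides of such a triangle lie in $\ov W$ and have length at most $C|J|$. Its image therefore has diameter at most $\int_J|\psi'|+Ct|J|\le C\int_J\psi^*$. Since $\int_O\psi^*\le Ct^{1-p}$, we obtain
\[
\cont(\psi(E_\e))\le Ct^{1-p}+Ct/\log(1/\e).
\]
Choose first $t$ and then $\e$.
\end{proof}

\subsection{Functions of bounded type}\label{secbt}

An analytic function in a half-plane is of bounded type if it is a quotient of two bounded analytic functions. These functions form an algebra. In the upper and lower half-planes this algebra contains the polynomials and the Cauchy transforms of finite measures on $\R$. If $f\not\equiv0$ is of bounded type, then its mean type
\[
\mt_\pm f=\limsup_{y\to\infty}\frac{\log|f(\pm iy)|}y
\]
is finite, and the mean type of a product is the sum of the mean types.

Krein's theorem states that an entire function $f\not\equiv0$ of bounded type in both half-planes has exponential type $\max(\mt_+f,\mt_-f)$. For such a function $\mt_+f+\mt_-f\ge0$. See \cite[Chapter 1]{dB} or \cite[Chapter 6]{RR}.

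\section{The model spaces}

\subsection{Weighted Paley--Wiener spaces}

Fix $\s$ as in \eqref{sigma}, and let $\|\cdot\|$ be the norm in $L^2(\s)$. For $I=[\theta-T,\theta+T]$, $T\ge0$, let $\cH(I)$ be the space of entire $f\in L^2(\s)$ for which $e^{-i\theta z}f(z)$ has exponential type at most $T$. Let $\cS(I)$ consist of the functions $\int e^{i\xi z}\chi(\xi)d\xi$, where $\chi$ is smooth and has compact support in the interior of $I$. The class $\cS(I)$ does not depend on $\s$, and it is closed under multiplication by $z$.

\begin{lem}\label{model}
$\cH(I)$ consists of those Fourier transforms of distributions supported in $I$ that lie in $L^2(\s)$. It is $\{0\}$ if $T=0$. For $T>0$ it is a Hilbert space in which $\cS(I)$ is dense, and its reproducing kernel is
\begin{equation}\label{KI}
\cK_I(u,v)=e^{i\theta(u-\bar v)}T^{\a+1}\cK_\s(Tu,Tv).
\end{equation}
\end{lem}

\begin{proof}
We may take $\theta=0$. Let $W$ be the density of $\s$. For $f\in\cH(I)$ we have $2\log^+|f|\le|f|^2W+|\log W|$, so $f$ is in the Cartwright class. Thus $\log|f(x\pm i)|-T$ is at most the Poisson integral of $\log|f|$. Jensen's inequality, applied to $|f|^2W$, gives $|f(x\pm i)|^2\le C|x+i|^{-\a}\|f\|^2$. By the Phragm\'en--Lindel\"of principle,
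\[
|f(z)|\le C(1+|z|)e^{T|\im z|}\|f\| .
\]
This gives completeness, the existence of the kernel and, by the Paley--Wiener--Schwartz theorem, the first statement. For $T=0$ the function $f$ is a polynomial in $L^2(\s)$, so it vanishes. Formula \eqref{KI} is a change of variables.

Finally, take $g\in\cS([-1,1])$ with $g(0)=1$. For $s<1$ and small $\e$ the function $f(sz)g(\e z)$ is in $\cS(I)$. It tends to $f$ in $L^2(\s)$ when first $\e\to0$ and then $s\to1$.
\end{proof}

\subsection{Approximation by polynomials}

From now on, when measures $\mu_j$ and degrees $n_j$ are given, $K_j$ is the kernel of degree $n_j$ for $\mu_j$, and $\|\cdot\|_j$ is the norm in $L^2(\mu_j)$. The next lemma assumes nothing about the supports.

\begin{lem}\label{transplant}
Suppose that $K_j\to\cK_I$ locally uniformly, where $|I|=2$. Then the following hold.
\begin{itemize}
\item[\rm(a)] The $\mu_j$ are locally uniformly bounded. Every vague limit point $\s'$ is supported on $\R$, and $\int|g|^2d\s'=\int|g|^2d\s$ for $g\in\cS([-1,1])$.
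\item[\rm(b)] For $g\in\cS(I)$ and an integer $M\ge1$ there are, for large $j$, polynomials $g_j$ of degree at most $n_j-M$ such that $g_j\to g$ locally uniformly, $\|g_j\|_j\to\|g\|$, and
\begin{equation}\label{tight}
\int(1+|z|)^{2M}|g_j|^2d\mu_j\le C .
\end{equation}
\item[\rm(c)] The kernels of degree $n_j-1$ also tend to $\cK_I$ locally uniformly.
\end{itemize}
\end{lem}

\begin{proof}
For every $b\in\C$ we have $\|K_j(\cdot,b)\|_j^2=K_j(b,b)\to\cK_I(b,b)>0$, and $|K_j(\cdot,b)|$ is bounded from below near $b$ for large $j$. So the $\mu_j$ are locally uniformly bounded.

Finite linear combinations of the functions $\cK_I(\cdot,b)$ are dense in $\cH(I)$. By a diagonal argument, every $f\in\cH(I)$ is therefore a locally uniform limit of polynomials $f_j$ of degree at most $n_j$ with $\|f_j\|_j\to\|f\|$. In particular,
\begin{equation}\label{fatou}
\int|f|^2d\s'\le\|f\|^2 .
\end{equation}
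Testing against the same combinations shows that $\|f\|\le\liminf\|f_j\|_j$ whenever polynomials $f_j$ of degree at most $n_j$ tend to $f\in\cH(I)$ pointwise.

Let $g\in\cS(I)$, $g\ne0$, and approximate $f=z^Mg$ as above. By Hurwitz's theorem $f_j$ has $M$ zeros tending to 0. Divide $f_j$ by the corresponding linear factors and call the quotient $g_j$. Then $g_j\to g$ locally uniformly, and $|z|^M|g_j|\le2|f_j|$ for $|z|\ge1$ and large $j$. This proves \eqref{tight}.

Along a subsequence with $\mu_j\to\s'$, \eqref{tight} gives $\|g_j\|_j^2\to\int|g|^2d\s'$. Hence $\|g\|^2\le\int|g|^2d\s'$, and by \eqref{fatou} equality holds. This completes (b).

By polarization $\s'$ and $\s$ give the same inner product on $\cS(I)$. Since
\[
4(\im z)^2|g|^2=2|zg|^2-z^2g\,\bar g-g\,\ov{z^2g},
\]
we get $\int(\im z)^2|g|^2d\s'=0$. The functions in $\cS(I)$ have no common zero, so $\s'$ is supported on $\R$. There $|e^{i\theta z}|=1$, and (a) follows.

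By (b) and the extremal property, the lower limit of the kernels of degree $n_j-1$ at $(b,b)$ is at least $\sup_g|g(b)|^2/\|g\|^2=\cK_I(b,b)$. So the orthonormal polynomials of degree $n_j$ tend to 0 pointwise. They are locally uniformly bounded, and (c) follows.
\end{proof}

\section{Local boundedness of the kernels}\label{secbound}

In this section and the next, the degrees $n_j$ are arbitrary and the measures $\mu_j$ satisfy three conditions.
\begin{description}
\item[(A1)] $\mu_j\to\s$ vaguely, with $\s$ as in \eqref{sigma}.
\item[(A2)] $\mu_j(\D_R\setminus\Lambda_j)\to0$ for every $R$. Here $\Lambda_j$ is the graph of $\varphi_j:\R\to\R$, the $\varphi_j$ have a common Lipschitz constant, and $\varphi_j\to0$ locally uniformly.
\item[(A3)] $\mu_j(\D_R)\le CR^q$ for all $R\ge1$ and all $j$, with some $q>0$.
\end{description}
Fix an integer $N>q/2$, and a real $b$ for which $K_j(b,b)$ is bounded.

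\subsection{Polynomials as quotients}

The measure $d\nu_j=\ov{K_j(z,b)}\,d\mu_j(z)$ satisfies $\int f\,d\nu_j=f(b)$ for $\deg f\le n_j$. Apply this to the polynomial $(f(z)-f(a))/(z-a)$ and multiply by $a-b$. With
\[
F_j(a)=1+(a-b)\,\cC\nu_j(a)
\]
the result is
\begin{equation}\label{identity}
f(a)F_j(a)=f(b)+(a-b)\,\cC(f\nu_j)(a).
\end{equation}
It is valid wherever $\cC\nu_j(a)$ converges absolutely. By the Cauchy--Schwarz inequality,
\begin{equation}\label{numer}
|f(b)|+\|f\nu_j\|\le C\|f\|_j .
\end{equation}

The total variation of $\nu_j$ need not be bounded, so we separate a polynomial part from $F_j$. Let $\nu_j'$ be the restriction of $\nu_j$ to $|z|\le1$, and let $\nu_j''$ be the restriction of $z^{-N}\nu_j$ to $|z|>1$. From
\[
\frac1{z-a}=\sum_{l<N}\frac{a^l}{z^{l+1}}+\frac{a^N}{z^N(z-a)}
\]
we get
\begin{equation}\label{F}
F_j(a)=1+(a-b)\big(Q_j(a)+\cC\nu_j'(a)+a^N\cC\nu_j''(a)\big),
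\end{equation}
where $Q_j$ is a polynomial of degree less than $N$. Let $M_j$ be 1 plus the largest modulus of its coefficients.

By (A3), $\int_{|z|>R}|z|^{-2N}d\mu_j\le CR^{q-2N}$ for $R\ge1$. The Cauchy--Schwarz inequality then shows that $\nu_j'$ and $\nu_j''$ have bounded variation and uniformly small tails. Together with (A2), it also shows that their restrictions $\rho_j',\rho_j''$ to $\C\setminus\Lambda_j$ tend to 0 in variation.

Let $\Phi_j$ be the right-hand side of \eqref{F} with $\nu_j',\nu_j''$ replaced by their restrictions to $\Lambda_j$. Then $\Phi_j$ is analytic off $\Lambda_j$, and
\begin{equation}\label{error}
F_j(a)-\Phi_j(a)=(a-b)\big(\cC\rho_j'(a)+a^N\cC\rho_j''(a)\big),\qquad \|\rho_j'\|+\|\rho_j''\|\to0 .
\end{equation}

\begin{lem}\label{denom}
Every subsequence has a further subsequence along which $\Phi_j/M_j$ converges locally uniformly in $\C\setminus\R$ to a function that vanishes identically in neither half-plane. If $M_j$ is bounded, then we can arrange that $Q_j\to Q$, that $\nu_j'\to\nu'$ and $\nu_j''\to\nu''$ weakly, and that $\Phi_j$ tends to
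\begin{equation}\label{Phi}
\Phi(a)=1+(a-b)\big(Q(a)+\cC\nu'(a)+a^N\cC\nu''(a)\big).
\end{equation}
This function satisfies $\Phi(b+iy)\to1$ as $y\to0$ from either side.
\end{lem}

\begin{proof}
We may assume that $\nu_j'$ and $\nu_j''$ converge weakly. For continuous $\chi$ with compact support, $|\int\chi\,d\nu_j'|^2\le C\int|\chi|^2d\mu_j$. So the limit $\nu'$ is absolutely continuous with respect to $\s$, and the same holds for $\nu''$. A compact subset of $\C\setminus\R$ stays at a positive distance from $\Lambda_j$ for large $j$. Hence the two Cauchy transforms in $\Phi_j$ converge uniformly on it.

If $M_j\to\infty$, then along a subsequence $\Phi_j/M_j$ tends to $(a-b)$ times a nonzero polynomial. If $M_j$ is bounded, we get \eqref{Phi} along a subsequence. Since $\nu'$ and $\nu''$ live on $\R$ and have no atom at $b$, dominated convergence gives $y\,\cC\nu'(b+iy)\to0$ and $y\,\cC\nu''(b+iy)\to0$.
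\end{proof}

\subsection{The upper estimate}

\begin{prop}\label{normal}
For every $R\ge1$ there is a $C_R$ such that $K_j(a,a)\le C_R/M_j^2$ for all $|a|\le R$ and all $j$.
\end{prop}

\begin{proof}
It is enough to prove this for large $j$ along a subsequence given by Lemma~\ref{denom}. Choose points $z_\pm\in\D_{1/4}(\pm2i)$ where the limit of $\Phi_j/M_j$ is not zero. For $0<s<1/4$ consider the domains
\[
D^\pm_{j,s}=\{x+iy:\ |x|,|y|<R+3,\ \ \pm(y-\varphi_j(x))>s\}.
\]
For large $j$ their boundaries consist of four Lipschitz graphs, and $\Phi_j$ is analytic on their closures. By Proposition~\ref{weakgraph}, the function $\Phi_j/M_j$ satisfies the assumptions of Lemma~\ref{small} in them, with $z_*=z_\pm$ and with $B$ independent of $j$ and $s$. So there is an $\e>0$ such that
\begin{equation}\label{bad}
\cont\big(\{a\in D_{j,s}^\pm:|\Phi_j(a)|<\e M_j\}\big)\le\frac1{8C_0}
\end{equation}
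for all large $j$ and all $s$, where $C_0$ is from Proposition~\ref{tolsa}.

Let $\deg f\le n_j$ and $\|f\|_j\le1$, and suppose that $|f(a_0)|>t$ for some $|a_0|\le R$. By the maximum principle the component of $\{|f|>t\}$ containing $a_0$ is unbounded. It therefore contains a polygonal path $\gamma\subset\D_{R+2}$ of diameter at least 1. Area almost every point lies off $\Lambda_j$ and is a point of absolute convergence of $\cC\nu_j$. By Fubini's theorem, after a small translation of $\gamma$ the same is true for almost every point of $\gamma$ with respect to length.

Let $\eta$ be the measure on $\gamma$ given by Proposition~\ref{tolsa}. It vanishes on sets of zero length. Letting $s\to0$ in \eqref{bad}, we see that $|\Phi_j|\ge\e M_j$ outside a set of $\eta$-measure at most $1/4$. For each of the three measures $\nu=f\nu_j,\ \rho_j',\ \rho_j''$, we have $|\cC\nu|\le5C_0\|\nu\|$ outside a set of $\eta$-measure at most $1/5$.

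Since $1/4+3/5<1$, there is a point $a\in\gamma$ where \eqref{identity} and all four estimates hold. For large $j$, independently of $f$, \eqref{error} gives $|F_j(a)|\ge\e M_j/2$. Now \eqref{identity} and \eqref{numer} yield
\[
t<|f(a)|\le\frac{C}{\e M_j}.
\]
Thus $|f|\le C/(\e M_j)$ on $\ov{\D_R}$. Take the supremum over $f$.
\end{proof}

\section{The limit kernels}\label{seclimit}

\begin{prop}\label{limit}
Assume {\rm(A1)--(A3)} and $K_j(0,0)\to1/L_\s$. Then every subsequence of $\{K_j\}$ has a further subsequence that converges locally uniformly to $\cK_I$, for some interval $I$ with $0\in I$ and $|I|=2$.
\end{prop}

\begin{proof}
By Proposition~\ref{normal} with $b=0$ and Montel's theorem, we may assume that $K_j\to K$ locally uniformly. By (A1), $K(\cdot,v)\in L^2(\s)$ for all $v\in\C$.

Let $b$ be any real number with $K(b,b)>0$, and use Section~\ref{secbound} for this $b$. Proposition~\ref{normal} at $a=b$ shows that $M_j$ is bounded. Along a further subsequence we get the function $\Phi$ in \eqref{Phi}. The measures $\nu'$, $\nu''$ there are the restrictions of
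\[
d\nu=\ov{K(x,b)}\,d\s(x)
\]
to $|x|\le1$ and of $x^{-N}\nu$ to $|x|>1$. In each half-plane $\Phi$ is of bounded type and not identically zero, and it grows at most polynomially along the imaginary axis. Hence
\[
t_\pm=-\mt_\pm\Phi\in[0,\infty).
\]
Put $I_b=[-t_+,t_-]$.

\emph{Step 1: $K(\cdot,v)\in\cH(I_b)$ for all $v$.} Let $f_j=K_j(\cdot,v)$ and $f=K(\cdot,v)$. The measures $f_j\nu_j$ have bounded variation and tend vaguely to $f\nu$. The functions $F_j$ are bounded in $L^1_{\rm loc}$ and tend to $\Phi$ as distributions. So we can pass to the limit in \eqref{identity}:
\[
f(a)\Phi(a)=f(b)+(a-b)\,\cC(f\nu)(a),\qquad a\notin\R .
\]
The right-hand side is of bounded type, with nonpositive mean types. Thus $f$ is of bounded type in both half-planes and $\mt_\pm f\le t_\pm$. Krein's theorem, applied to $e^{-i\theta z}f$ with $\theta=(t_--t_+)/2$, gives $f\in\cH(I_b)$. As $K(\cdot,b)\neq0$, the interval $I_b$ is not a point.

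\emph{Step 2: $K(\cdot,b)=\cK_{I_b}(\cdot,b)$.} For $g\in\cS(I_b)$ set
\[
E(a)=g(a)\Phi(a)-\int\frac{x-b}{x-a}\,g(x)\,d\nu(x),\qquad a\notin\R .
\]
For $R>1$, the function $\Phi(a)$ differs from $\int_{-R}^R\frac{x-b}{x-a}d\nu(x)$ by a function analytic in $\D_R$. So $E$ differs by such a function from
\[
-\int_{-R}^R(x-b)\frac{g(x)-g(a)}{x-a}\,d\nu(x).
\]
Therefore $E$ extends to an entire function, and it is of bounded type in both half-planes.

For some $\delta>0$ we have $|g(\pm iy)|\le Ce^{(t_\pm-\delta)y}$ for $y>0$, while $|\Phi(\pm iy)|\le e^{(\delta/2-t_\pm)y}$ for large $y$. The integral in $E$ also tends to 0 along the imaginary axis. Hence $E(\pm iy)\to0$ as $y\to\infty$. By Krein's theorem $E$ has exponential type zero. Being bounded on a line, it is constant, and so $E\equiv0$.

Now put $a=b+iy$ and let $y\to0$. Since $\Phi(b+iy)\to1$ and $|x-b|\le|x-a|$, we obtain
\[
g(b)=\int g(x)\ov{K(x,b)}\,d\s(x).
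\]
By Step 1 and the density of $\cS(I_b)$, this proves the claim.

\emph{Step 3: one interval serves for all $b$.} Let $I=I_0\cap I_b$. By Step 1 and Lemma~\ref{model}, both $K(\cdot,0)$ and $K(\cdot,b)$ lie in $\cH(I)$. By Step 2 they are its reproducing kernels at $0$ and $b$. Thus $\cK_I(0,0)=\cK_{I_0}(0,0)=1/L_\s$, and \eqref{KI} gives $|I|=|I_0|=2$. So $I=I_0$.

We have shown that $K(\cdot,b)=\cK_{I_0}(\cdot,b)$ for all real $b$ near 0. By analytic continuation $K=\cK_{I_0}$.
\end{proof}

\section{Proof of Theorem \ref{th2}}

We may assume $z_0=0$ and $\tau=1$.

\subsection{The direct part}\label{secdirect}

From $\mu_r\to\s$ we get
\begin{equation}\label{rv}
m(tr)/m(r)\to t^{\a+1},\qquad r\to0,\quad t>0 .
\end{equation}
Since $m$ is monotone and bounded, it follows that $m(r)\to0$ and that $m(2r)\le Cm(r)$ for all $r>0$. It also follows that, if $\l_n\to0$, then a sequence $r_n\to0$ with \eqref{scale} exists and is unique up to $\sim$.

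For any $r_j\to0$ the measures $\mu_j=\mu_{r_j}$ satisfy (A1), and the doubling inequality gives (A3). For (A2) take $\varphi_j(x)=\varphi(r_jx)/r_j$. By \eqref{graph}, $\varphi(0)=0$ and $\mu_j(\D_R\setminus\Lambda_j)\to0$. The graph of any limit point of $\{\varphi_j\}$ then contains the support of $\s$, so $\varphi_j\to0$. The kernel of degree $n$ for $\mu_r$ is $m(r)K_n(ru,rv)$.

Suppose that $\l_n\not\to0$, so that $K_n(0,0)$ is bounded. If $\sup_nK_n(z,z)$ were unbounded in every neighborhood of 0, then we could choose $r_j\to0$ and $n_j$ with
\[
m(r_j)\sup_{|z|\le r_j}K_{n_j}(z,z)\to\infty .
\]
This contradicts Proposition~\ref{normal}, and the alternative in (a) is proved. By Runge's theorem $K_n(z,z)\to\infty$ in the unbounded component of the complement of the support. So on the outer boundary we must have $\l_n\to0$.

Finally, let $\l_n\to0$, and let $r_n$ satisfy \eqref{scale}. By Proposition~\ref{limit} the functions $m(r_n)K_n(r_nu,r_nv)$ form a normal family. All their limit points lie in the compact family $e^{i\theta(u-\bar v)}\cK_\s(u,v)$, $|\theta|\le1$. Let $\theta_n$ give the closest member of this family, in a metric of locally uniform convergence. Then \eqref{univ} holds. \qed

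\subsection{The converse part}

Assume \eqref{univ}, and put $\mu^{(n)}(E)=L_\s\,\mu(r_nE)/\l_n$. The kernel of degree $n$ for $\mu^{(n)}$ is $\l_nK_n(r_nu,r_nv)/L_\s$. So Lemma~\ref{transplant} applies along every subsequence on which $\theta_n$ converges.

First we show that $r_n/r_{n-1}\to1$. Set
\[
D_n(y)=(\l_n/L_\s)^2K_n(iy,iy)K_n(-iy,-iy),\qquad D(y)=\cK_\s(iy,iy)\cK_\s(-iy,-iy).
\]
The exponential factors in \eqref{univ} cancel in this product, so $D_{n-1}(r_{n-1}y)\to D(y)$ locally uniformly. By Lemma~\ref{transplant}(c), $\l_{n-1}\sim\l_n$, and also $D_{n-1}(r_ny)\to D(y)$ locally uniformly. If $r_n/r_{n-1}$ or its reciprocal had a limit point $t<1$, then $D(ty)=D(y)$ for all $y$, and $D$ would be constant. But $D$ is unbounded, because $\cS([-1,1])$ contains functions that grow exponentially in both imaginary directions.

Let $\s'$ be the vague limit of $\mu^{(n)}$ along some subsequence, and fix $T>1$. Let $n'$ be the first index after $n$ with $r_{n'}\le r_n/T$. Then $r_n/r_{n'}\to T$. Along a further subsequence $\mu^{(n')}\to\s''$. Both limits are nonzero by Lemma~\ref{transplant}(a). Since $\mu^{(n')}(E)$ is a constant multiple of $\mu^{(n)}(Er_{n'}/r_n)$, we get $\s''(E)=c\,\s'(E/T)$ with some $0<c<\infty$. Lemma~\ref{transplant}(a) for $\s''$ now gives
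\[
c\int|g|^2d\s'=T^{\a+1}\int|g|^2d\s,\qquad g\in\cS([-T,T]).
\]
The same lemma for $\s'$ shows that $c=T^{\a+1}$. Thus $\int|g|^2d\s'=\int|g|^2d\s$ for all $g\in\cS([-T,T])$ and all $T$.

Apply this to $\sqrt Tg(T(x-t))$, $t\in\R$, where $g\in\cS([-1,1])$, $g(0)\ne0$ and $\int|g|^2dx=1$. The case $T=1$ shows that $\s'$ has polynomial growth. Integrating in $t$ against a test function and letting $T\to\infty$, we obtain $\s'=\s$.

Hence $\mu^{(n)}\to\s$. Evaluating on $\D_1$ gives \eqref{scale}, so $\mu_{r_n}\to\s$. Since $r_n\to0$ and $r_n/r_{n-1}\to1$, it follows that $\mu_r\to\s$ as $r\to0$. \qed

\subsection{An example}\label{secex}

Let $G$ be the unit disk with the cusp $\{x\ge0,\ |y|\le x^2\}$ removed. Let $\mu$ be half of the arc measure on $\partial G$ plus the arc measure on $[-1,0]$. Then $\mu$ is flat at 0, with $m(r)\sim r$.

Let $\phi$ map $G$ conformally onto $\D_1$ so that the boundary point 0 goes to 1. The powers of $(1+\phi)/2$ are uniform limits of polynomials on $\ov G$, and they tend to 0 in $L^2(\mu)$. Hence $\l_n(\mu,0)\to0$.

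Cauchy's formula on $\partial G$ gives $K_n(iy,iy)\le C/|y|$ for small real $y\neq0$ and all $n$. If bulk universality held at 0, then Theorem~\ref{th2}(b) would give $\tau=\pm1$ and $\l_n\sim\pi r_n$. Multiplying the relations \eqref{univ} at $u=v=it$ and at $u=v=-it$, we would get $(\sinh 2t)/(2t)\le C/t$ for all $t>0$. So bulk universality fails at 0.

\section{Proof of Theorem \ref{th1}}

The necessity follows from Theorem~\ref{th2}(b) and \eqref{rv}. For the sufficiency, and for the statement on the outer boundary, we only need to show that $\mu$ is concentrated on a graph at $\mu$-almost every flat point. We use a known covering argument for doubling measures, cf.\ \cite{Nap}.

After a finite decomposition and rotations, it is enough to consider the flat points whose tangent makes an angle at most $\pi/16$ with $\R$. Let $X(z)$ be the set of $\zeta$ for which the line through $z$ and $\zeta$ makes an angle greater than $\pi/8$ with $\R$. Let $E_k$ be the set of those flat points $z$ under consideration for which
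\[
\mu(\D_{3r}(z))\le10\,\mu(\D_{r/3}(z)),\qquad
\mu(\D_{2r}(z)\cap X(z))\le\tfrac1{20}\,\mu(\D_{2r}(z))
\]
for all $r\le1/k$. By flatness, each of these points is in some $E_k$.

Let $z,z'\in E_k$ with $0<r=|z-z'|\le1/k$, and suppose that the line through them makes an angle at least $\pi/4$ with $\R$. Since $1/3<\sin(\pi/8)$, the disk $\D_{r/3}(z')$ lies in $\D_{2r}(z)\cap X(z)$. Then
\[
\mu(\D_{r/3}(z'))\le\tfrac1{20}\,\mu(\D_{3r}(z'))\le\tfrac12\,\mu(\D_{r/3}(z')),
\]
which is impossible for a point of the support. So every subset of $E_k$ of diameter at most $1/k$ lies on the graph $\Lambda$ of a function with Lipschitz constant 1. The chords of $\Lambda$ make angles at most $5\pi/16$ with the tangent of $\mu$ at any point of $E_k$. Thus $\Lambda$ is also a Lipschitz graph over that tangent.

We have covered the flat points by countably many such graphs. By the Lebesgue--Besicovitch density theorem \cite[Chapter 2]{Mat}, \eqref{graph} holds at $\mu$-almost every point of each of them. Now apply Theorem~\ref{th2}(a).

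Finally, let $\G$ be rectifiable. At almost every $z_0\in\G$ the length measure on $\G$ is flat and gives $\D_r(z_0)$ a mass $\sim2r$. Almost every $z_0$ is also a Lebesgue point of $w$ at which the singular part of $\mu$ gives $\D_r(z_0)$ mass $o(r)$; see \cite[Chapters 2 and 16]{Mat}. If $w(z_0)>0$ at such a point, then $\mu$ is flat there and $m(r)\sim w(z_0)r$. A $\mu$-null set meets $\{w>0\}$ in a set of zero length. Since $L_0=\pi$, the stated $r_n$ satisfies \eqref{scale}. \qed

\section{Proof of Theorem \ref{th3}}\label{secend}

Take $z_0=0$ and $\tau=1$. Following \cite{DT}, let $\tilde\mu$ be the even measure whose image under $z\mapsto z^2$ is $\mu$. Its tangent at 0 is $\tilde\s=|x|^{2\a+1}dx$ on $\R$, and its normalizing function is $\tilde m(r)=m(r^2)$.

We check that $\tilde\mu$ is concentrated on a graph. The part of $\Lambda$ over $x\le0$ can be omitted from \eqref{graph}, because the tangent of $\mu$ has no mass in the closed left half-plane. As in Section~\ref{secdirect}, $\varphi(x)=o(x)$ as $x\to0+$. The derivative of $\sqrt{x+i\varphi(x)}$ therefore has argument $\arg(1+i\varphi'(x))+o(1)$. For small $x>0$ this stays in a compact subinterval of $(-\pi/2,\pi/2)$. So near 0 the curves $\pm\sqrt{x+i\varphi(x)}$, $x\ge0$, form a Lipschitz graph, as required.

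Even and odd polynomials are orthogonal in $L^2(\tilde\mu)$. Hence
\begin{equation}\label{lift}
K_n(u^2,v^2)=\tfrac12\big(\tilde K_{2n}(u,v)+\tilde K_{2n}(-u,v)\big).
\end{equation}
In particular $\l_n(\mu,0)=\l_{2n}(\tilde\mu,0)=\l_{2n+1}(\tilde\mu,0)$, and $K_n(u^2,u^2)\le\tilde K_{2n}(u,u)$. If 0 is on the outer boundary for $\mu$, then the kernels $\tilde K_n$ are unbounded in every neighborhood of 0, and Theorem~\ref{th2}(a) gives $\l_n\to0$.

Apply Theorem~\ref{th2}(a) to $\tilde\mu$ with $\tilde r_{2n}=\tilde r_{2n+1}=\sqrt{r_n}$. Both $\tilde K_n$ and $\cK_{\tilde\s}$ are invariant under $(u,v)\mapsto(-u,-v)$, so $\theta_n\to0$. The theorem follows by inserting \eqref{bessel}, with $2\a+1$ in place of $\a$, into \eqref{lift}. \qed

\section{Proof of Theorem \ref{th4} and Corollary \ref{cor}}

Again $z_0=0$ and $\tau=1$.

\subsection{Invariance of the scale}

We prove a more general statement, which also allows jumps and slowly varying factors.

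\begin{prop}\label{compare}
Let $h$ be a positive Borel function on $\C\setminus\{0\}$ with $h(z)\le Ch(z')$ whenever $1/2\le|z/z'|\le2$. Assume that at 0 both $\mu$ and $\mu^*=h\mu$ are concentrated on a graph, and that they have tangents $\s,\s^*$ of the form \eqref{sigma}, with normalizing functions $m,m^*$. If $r_n\to0$ and $\l_n(\mu,0)\sim L_\s m(r_n)$, then $\l_n(\mu^*,0)\sim L_{\s^*}m^*(r_n)$.
\end{prop}

\begin{proof}
For either measure and small $r$, the annulus $\D_r\setminus\D_{r/2}$ carries a proportion of the mass of $\D_r$ that is bounded from below. So $m^*(r)$ and $h(r)m(r)$ are comparable. Iterating the assumption on $h$, we find an integer $M\ge1$ such that, for small $r$,
\begin{equation}\label{dom}
d\mu^*_r\le C|z|^{2M-2}d\mu_r\qquad\text{on }|z|\ge1 .
\end{equation}

Pass to a subsequence along which the kernels of degree $n$ for $\mu_{r_n}$ tend to some $\cK_I$, $|I|=2$. For $g\in\cS(I)$ with $g(0)=1$ let $g_n$ be the polynomials of Lemma~\ref{transplant}(b). By \eqref{tight} and \eqref{dom},
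\[
\int|g_n|^2d\mu^*_{r_n}\to\int|g|^2d\s^*.
\]
By Lemma~\ref{model} for $\s^*$, the infimum of the right-hand side over such $g$ is $L_{\s^*}$. Every subsequence contains one of the kind just used, so
\[
\limsup_{n\to\infty}\frac{\l_n(\mu^*,0)}{m^*(r_n)}\le L_{\s^*}.
\]
In particular $\l_n(\mu^*,0)\to0$. If $r_n^*$ satisfies \eqref{scale} for $\mu^*$, then \eqref{rv} for $m^*$ gives $\limsup r_n^*/r_n\le1$. The assumptions are now symmetric in $\mu$ and $\mu^*$, and so $r_n^*\sim r_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
We have $\mu(\D_r)\le Cr$ and $\mu(\D_r\setminus\Lambda)=o(r)$. Summation over dyadic annuli gives $\mu^*(\D_r)\le Cr^{\a+1}$ and $\mu^*(\D_r\setminus\Lambda)=o(r^{\a+1})$. It follows that the tangent of $\mu^*$ is $|x|^\a$ times that of $\mu$, that $m^*(r)\sim w_0r^{\a+1}$, and that $\mu^*$ is concentrated on the same graph.

In the flat case, apply Proposition~\ref{compare} with $r_n=\l_n/(\pi w_0)$.

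In the endpoint case, apply it to the measure $\tilde\mu$ of Section~\ref{secend}, with $h(z)=|z|^{2\a}$. Since $L_1=4$, we get $\l_n\sim4w_0\tilde r_{2n}^{\,2}$ and $\l_n(\mu^*,0)\sim L_{2\a+1}w_0\tilde r_{2n}^{\,2\a+2}$. It remains to note that $L_{2\a+1}=4^{\a+1}\G(\a+1)\G(\a+2)$.
\end{proof}

\subsection{The phase for regular measures}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $m(r)\sim w(0)r^{\a+1}$, so by \eqref{dt} the stated $r_n$ satisfies \eqref{scale}. In view of Theorem~\ref{th2}(a), we only have to identify the interval $I$ in a limit $\cK_I$ of the rescaled kernels.

Put $a_\pm=A_\pm/(\pi\omega_\G(0))$. Since $\omega_\G(0)=(A_++A_-)/2\pi$ (see \cite[Section 8]{DT}), we have $a_++a_-=2$. So it is enough to show that $I\subset[-a_+,a_-]$. The Green's function is $C^1$ up to the arc from either side, whence, locally uniformly,
\begin{equation}\label{green}
n\,g_\Omega(r_nu)\to a_\pm|\im u|,\qquad \pm\im u\ge0 .
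\end{equation}

Let $g\in\cS(I)$, $g\ne0$. Take $g_n$ from Lemma~\ref{transplant}(b) with $M=1$, and set $P_n(z)=g_n(z/r_n)$. By \eqref{tight}, $\a>-1$ and the local boundedness of $g_n$, we have $\int_J|P_n|^2ds\le C/n$ on a fixed arc $J\subset\G$ around 0. The Nikolskii inequality $\|P\|_{J'}^2\le Cn\int_J|P|^2ds$ of \cite[Section 2.2]{DT} gives $|P_n|\le C$ on a smaller arc $J'$ around 0. By regularity, $\|P_n\|_\G\le e^{o(n)}$.

Fix $\e>0$. By \cite[Section 2.1]{DT} there are polynomials $S_n$ of degree at most $\e n$ with $S_n(0)=1$, with $|S_n|\le1$ on $\G$, and with $|S_n|\le Ce^{-cn}$ on $\G\setminus J'$ for some $c>0$. Then $\|P_nS_n\|_\G\le C$. Apply the Bernstein--Walsh inequality $|P|\le\|P\|_\G\exp(g_\Omega\deg P)$ to $S_n$ and to $P_nS_n$. By \eqref{green}, a subsequence of $S_n(r_nu)$ tends to an entire function $S$ with
\[
S(0)=1,\qquad |S(u)|\le e^{2\e|\im u|},\qquad \mt_\pm(gS)\le(1+\e)a_\pm .
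\]
By Section~\ref{secbt}, $\mt_\pm S\ge-2\e$, and so $\mt_\pm g\le(1+\e)a_\pm+2\e$. Letting $\e\to0$, we get $\mt_\pm g\le a_\pm$ for all nonzero $g\in\cS(I)$. This means that $I\subset[-a_+,a_-]$.
\end{proof}

\end{document}
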